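\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\id}{\mathrm{id}}

\title[On Moser's theorem for open manifolds]{On Moser's theorem for open manifolds and a theorem of McDuff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two cohomologous symplectic forms taming the same almost complex structure on an open manifold are symplectomorphic as soon as they give the same area to positive currents. This extends McDuff's theorem on K\"ahler manifolds of nonpositive curvature, and it determines the symplectic structure of locally symmetric varieties, of singular K\"ahler--Einstein metrics, and of the canonical metrics of hyperconvex domains.
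\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the symplectic structure of noncompact K\"ahler manifolds.

Let $M$ be a connected manifold without boundary, equipped with an almost complex structure $J$. For two $2$-forms $\alpha,\beta$ on $M$, we write $\alpha\geq\beta$ if $\alpha(v,Jv)\geq\beta(v,Jv)$ for all tangent vectors $v$, and $\alpha>0$ if $\alpha(v,Jv)>0$ for all $v\neq0$. A closed form $\omega>0$ is symplectic, and is said to \emph{tame} $J$. K\"ahler forms are the basic examples. When $M$ is compact, Moser's theorem \cite{moser} shows that cohomologous taming forms are symplectomorphic. This fails on open manifolds, as one sees by comparing the flat form and the Fubini--Study form on $\C^n$.

For open surfaces the problem was solved by Greene and Shiohama \cite{greene_shiohama}: the only invariants are the total area and the set of ends of finite area. In higher dimensions, McDuff \cite{mcduff} proved that a simply connected complete K\"ahler manifold of nonpositive sectional curvature, such as a Hermitian symmetric space $G/K$ of noncompact type, is symplectomorphic to the standard $\R^{2n}$. Her theorem was extended to holomorphic coadjoint orbits by Deltour \cite{deltour}, to contractible homogeneous K\"ahler manifolds by Loi and Mossa \cite{loi_mossa}, and recently to almost K\"ahler manifolds by Cristofaro-Gardiner \cite{cg}. Eliashberg and Gromov \cite{eliashberg_gromov} showed that a Stein manifold has a canonical symplectic structure, and a stability theorem for cylindrical ends is given in \cite{cpt}. The hypotheses of these results (on the curvature, a moment map, or the growth of a primitive) serve to make some vector field complete. Many natural metrics, for instance singular K\"ahler--Einstein metrics, come with no estimate of this kind.

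We replace all such hypotheses by a condition on areas, as in dimension two. The objects whose areas are measured are the \emph{positive currents}, which are averages of pieces of $J$-holomorphic curves; see paragraph \ref{subsection:currents}. Such a current $T$ has an area $T(\omega)\in[0,+\infty]$ for each taming form $\omega$. We say that $T$ is \emph{closed at infinity} if its boundary $\partial T$ has compact support. In this case $\partial T(\lambda)$ is a real number for every $1$-form $\lambda$. Here is our main result.

\begin{thm}
\label{thm:mainthm}
Let $\omega_0$ and $\omega_1=\omega_0+d\lambda$ be two symplectic forms taming $J$.
\begin{enumerate}
\item If every positive current $T$ closed at infinity satisfies
\begin{equation}
\label{eq:area}
T(\omega_1)\leq T(\omega_0)+\partial T(\lambda),
\end{equation}
then $(M,\omega_1)$ embeds symplectically into $(M,\omega_0)$.
\item If equality holds in \eqref{eq:area} for all these currents, then there is a diffeomorphism $F$ of $M$, isotopic to the identity, such that $F^*\omega_1=\omega_0$.
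\end{enumerate}
If a compact Lie group preserves $J$, $\omega_0$ and $\lambda$, these maps can be chosen equivariant.
\end{thm}

\begin{rem}
Any two symplectic forms joined by a straight segment of symplectic forms tame a common $J$ \cite[Section 2]{mnw}, so the theorem covers the usual setting of Moser's argument. For $M=\R^2$, the hypothesis of (2) says exactly that the total areas agree. In general, \eqref{eq:area} is necessary and sufficient for the interpolation property on which the proof rests (Theorem \ref{thm:interpolation}); we do not claim that it is necessary for the existence of an arbitrary embedding. Currents cannot be replaced by curves in the statement (Example \ref{exmp:irrational}).
\end{rem}

Set $d^cu=-du\circ J$, and call \emph{exhaustion} a smooth real function which tends to $+\infty$ at infinity. The next result says that the symplectic structure depends only on the leading term of a potential. It assumes neither completeness nor any bound on the derivatives of $u$.

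\begin{thm}
\label{thm:potentials}
Let $\omega_0$ and $\omega_1=\omega_0+dd^cu$ be two symplectic forms taming $J$. Suppose that $u=o(\rho)$ at infinity, where $\rho$ is an exhaustion such that $dd^c\rho\leq C\omega_0$ for some constant $C>0$. Then $(M,\omega_0)$ and $(M,\omega_1)$ are symplectomorphic.
\end{thm}

We give three applications. The first one contains the counterpart of McDuff's theorem for the arithmetic quotients of $G/K$. We write $\FS=dd^c\log|z|^2$ for the Fubini--Study form.

\begin{cor}
\label{cor:projective}
Let $X\subset\C P^N$ be a projective variety, $U$ a Zariski open subset of its smooth locus, and $\omega=c\,\FS+dd^cu$ a K\"ahler form on $U$, with $c>0$. If $u=o\bigl(\log\dist(\cdot,X\setminus U)\bigr)$ near $X\setminus U$, then $(U,\omega)$ is symplectomorphic to $(U,c\,\FS)$. This applies to:
\begin{enumerate}
\item[a)] the Bergman form of $U=\Gamma\backslash G/K$, where $\Gamma$ is a neat arithmetic group and $X$ is the Baily--Borel compactification;
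\item[b)] the complete K\"ahler--Einstein form of $U=X\setminus D$, where $X$ is smooth, $D$ has simple normal crossings, and $K_X+D$ is ample;
\item[c)] the singular K\"ahler--Einstein form on the smooth locus of a polarized variety with log terminal singularities, when $K_X$ is the polarization or is torsion.
\end{enumerate}
\end{cor}

On a Stein manifold, the canonical structure of Eliashberg and Gromov is represented by $\Omega_\psi=dd^ce^\psi$, for any strictly plurisubharmonic exhaustion $\psi$. Recall that $M$ is \emph{hyperconvex} if it has a smooth plurisubharmonic function $\sigma<0$ whose sublevel sets $\{\sigma\leq c\}$, $c<0$, are compact.

\begin{cor}
\label{cor:stein}
An exact K\"ahler form $\omega$ on a Stein manifold $M$ is symplectomorphic to $\Omega_\psi$ in each of the following cases:
\begin{enumerate}
\item[a)] $M$ is a closed submanifold of $\C^N$, and $\omega=dd^c\phi$ with $\phi/\log|z|\to+\infty$;
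\item[b)] $M$ is hyperconvex, and $\omega=dd^c\phi$ for some exhaustion $\phi$;
\item[c)] $M$ is hyperconvex, and $\omega$ is complete with bounded curvature.
\end{enumerate}
In particular, the Bergman form and the complete K\"ahler--Einstein form of a bounded hyperconvex domain are symplectomorphic. On a bounded convex domain, and on the Teichm\"uller space of a closed surface of genus at least two, these forms and all complete K\"ahler forms of bounded curvature are symplectomorphic to the standard $\R^{2n}$.
\end{cor}

The last application concerns the setting of \cite{mcduff,cg}, whose theorems are the case $\omega'=\omega$.

\begin{cor}
\label{cor:hadamard}
Let $(M,\omega,J,g)$ be a simply connected complete almost K\"ahler manifold of nonpositive sectional curvature, and let $r$ be the distance to a point. Then every symplectic form $\omega'$ on $M$ such that
\[
\omega'\geq\frac{c}{(1+r^2)\log(2+r)}\,\omega
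\]
for some $c>0$ is symplectomorphic to the standard $\R^{2n}$.
\end{cor}

Here the logarithm cannot be raised to a power greater than $1$, since the flat plane would then carry such a form of finite area.

The duality between taming forms and positive currents is due to Sullivan \cite{sullivan}; see also \cite{harvey_lawson}. Infinite compositions of compactly supported isotopies are used for Liouville manifolds in \cite{eliashberg_gromov} and \cite[Chapter 11]{cieliebak_eliashberg}. Gluing potentials by a maximum is classical, and has been used to compare K\"ahler forms on large compact sets, for example in \cite{witt_nystrom,mclean}. To our knowledge, Theorems \ref{thm:mainthm} and \ref{thm:potentials}, which concern the whole manifold, are new.

Section \ref{section:preliminaries} collects definitions and standard facts. Our main tool, a version of Sullivan's duality with compact supports, is established in section \ref{section:sullivan}, and Theorem \ref{thm:mainthm} is deduced from it in section \ref{section:proof_mainthm}. Section \ref{section:projective} proves Theorem \ref{thm:potentials} and Corollary \ref{cor:projective}, and section \ref{section:stein} proves the other two corollaries.

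\section{Preliminaries}
\label{section:preliminaries}

All forms are smooth. A \emph{cutoff} is a smooth function $M\to[0,1]$ with compact support.

\subsection{Positive currents}
\label{subsection:currents}

Fix an auxiliary Riemannian metric on $M$, with unit tangent bundle $S$, and write $S_B$ for the part of $S$ above a subset $B\subset M$. A $2$-form $\alpha$ defines the function $\widehat\alpha(v)=\alpha(v,Jv)$ on $S$.

\begin{defn}
A \emph{positive current} is a linear form on compactly supported $2$-forms of the type
\[
T(\alpha)=\int_S\widehat\alpha\,dm,
\]
where $m$ is a positive Radon measure on $S$. Its \emph{boundary} is defined by $\partial T(\nu)=T(d\nu)$, for all compactly supported $1$-forms $\nu$.
\end{defn}

If $\alpha\geq0$ outside a compact set, the same integral defines $T(\alpha)\in\,]-\infty,+\infty]$. It is the limit of $T(\chi_j\alpha)$ for any sequence of cutoffs $\chi_j$ which increases to $1$ and is eventually equal to $1$ on each compact set. If $\alpha>0$ and $m\neq0$, then $T(\alpha)>0$.

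When $T$ is closed at infinity, we set $\partial T(\lambda)=T(d(\chi\lambda))$ for any $1$-form $\lambda$, where $\chi$ is a cutoff equal to $1$ near $\supp\partial T$. This number depends only on the germ of $\lambda$ along $\supp\partial T$.

\subsection{Plurisubharmonic functions}

A function $u$ is \emph{plurisubharmonic} if $dd^cu\geq0$, and \emph{strictly} so if $dd^cu>0$. Whether or not $J$ is integrable, we have
\begin{equation}
\label{eq:square}
(du\wedge d^cu)(v,Jv)=du(v)^2+du(Jv)^2\geq0
\end{equation}
and, for every smooth function $h$ of one variable,
\begin{equation}
\label{eq:chain}
dd^ch(u)=h'(u)\,dd^cu+h''(u)\,du\wedge d^cu.
\end{equation}

Let $\psi$ be a strictly plurisubharmonic exhaustion. By \eqref{eq:chain}, the form $\Omega_\psi=dd^ce^\psi$ tames $J$. The following fact is well known.

\begin{lem}
\label{lem:standard}
If $\psi$ has exactly one critical point, and this point is nondegenerate, then $(M,\Omega_\psi)$ is symplectomorphic to the standard $\R^{2n}$.
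\end{lem}

\begin{proof}
Define the Liouville field $\xi$ by $\imath(\xi)\Omega_\psi=e^\psi d^c\psi$. Evaluating on $J\xi$, and using \eqref{eq:square} and \eqref{eq:chain}, we find
\[
e^\psi d\psi(\xi)=\Omega_\psi(\xi,J\xi)\geq e^\psi d\psi(\xi)^2 .
\]
The equality shows that $\xi$ is gradient-like for $\psi$. The inequality gives $0\leq d\psi(\xi)\leq1$, so $\xi$ is complete. Thus $M$ is a complete Weinstein manifold with a single critical point, and such a manifold is symplectomorphic to $\R^{2n}$ \cite[Corollaries 11.21 and 11.27]{cieliebak_eliashberg}.
\end{proof}

\subsection{Compactly supported deformations}

We only ever integrate vector fields with compact support.

\begin{lem}
\label{lem:moser}
Let $\alpha$ and $\alpha+d\mu$ be symplectic forms taming $J$, where $\mu$ has compact support. There is an isotopy $(\varphi^t)_{t\in[0,1]}$, supported in $\supp\mu$, with $\varphi^0=\id$ and $(\varphi^1)^*(\alpha+d\mu)=\alpha$. It is equivariant under any group preserving $\alpha$ and $\mu$.
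\end{lem}

\begin{proof}
The forms $\alpha+t\,d\mu$ tame $J$, hence are symplectic. Following \cite{moser}, take the flow of the vector field $\xi_t$ defined by $\imath(\xi_t)(\alpha+t\,d\mu)=-\mu$.
\end{proof}

\section{A noncompact version of Sullivan's duality}
\label{section:sullivan}

In this section, we characterize the pairs of taming forms which can be glued together, one on a given compact set and the other near infinity.

\begin{thm}
\label{thm:interpolation}
Let $\omega_0$ and $\omega_1=\omega_0+d\lambda$ be symplectic forms taming $J$. The following assertions are equivalent:
\begin{enumerate}
\item[(\emph{i})] every positive current closed at infinity satisfies \eqref{eq:area};
\item[(\emph{ii})] for every compact set $L\subset M$, there is a compactly supported $1$-form $\mu$ such that $\mu=\lambda$ near $L$ and $\omega_0+d\mu>0$.
\end{enumerate}
\end{thm}

The idea is to cut $\lambda$ off arbitrarily, and then to restore positivity by a correction supported far away. If no correction exists, the Hahn--Banach theorem produces currents whose areas are uniformly bounded, and their limit violates \eqref{eq:area}.

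\begin{lem}
\label{lem:duality}
Let $L\subset M$ be compact, and let $\beta$ be a $2$-form such that $\beta>0$ outside a compact set. Suppose that $T(\beta)>0$ for every nonzero positive current $T$ with $\supp\partial T\subset L$. Then there is a $1$-form $\nu$, with compact support contained in $M\setminus L$, such that $\beta+d\nu>0$ on $M$.
\end{lem}

\begin{proof}
Choose a compact set $B$ such that $\beta>0$ outside the interior of $B$. Let $(B_j)$ be an increasing sequence of compact sets which contain $B$ and whose interiors cover $M$. Assume that $\nu$ does not exist.

In the Banach space of continuous functions on $S_{B_j}$, consider the affine subspace
\[
A_j=\bigl\{\widehat\beta+\widehat{d\nu}\ ;\ \nu\text{ has compact support in }\mathrm{int}(B_j)\setminus L\bigr\}.
\]
Since $\beta>0$ outside $B_j$, our assumption implies that $A_j$ does not meet the open convex cone of everywhere positive functions. By the Hahn--Banach theorem, some nonzero continuous linear form is nonnegative on this cone and nonpositive on $A_j$. It is a positive measure $m_j$ on $S_{B_j}$. Being bounded above on $A_j$, it vanishes on the direction of $A_j$. Hence
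\begin{equation}
\label{eq:mj}
\int\widehat\beta\,dm_j\leq0
\quad\text{and}\quad
\int\widehat{d\nu}\,dm_j=0
\end{equation}
for all $\nu$ with compact support in $\mathrm{int}(B_j)\setminus L$.

As $\widehat\beta>0$ outside $S_B$, the first relation forces $m_j(S_B)>0$. We normalize $m_j$ so that $m_j(S_B)=1$. The same relation then gives
\[
\int_{S\setminus S_B}\widehat\beta\,dm_j\leq\max_{S_B}|\widehat\beta|.
\]
The function $\widehat\beta$ is continuous and positive on the closure of $S\setminus S_B$. So the measures $m_j$ are uniformly bounded on each compact subset of $S$, and a subsequence converges vaguely to a positive Radon measure $m$. Since $S_B$ is compact, $m(S_B)\geq1$.

Let $T$ be the nonzero positive current defined by $m$. The second relation in \eqref{eq:mj} passes to the limit, and shows that $\supp\partial T\subset L$. If $\chi$ is a cutoff equal to $1$ on $B$, then
\[
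\int\chi\widehat\beta\,dm_j\leq\int\widehat\beta\,dm_j\leq0,
\]
whence $T(\chi\beta)\leq0$. Letting $\chi$ increase to $1$, we obtain $T(\beta)\leq0$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interpolation}]
Assume (\emph{i}). Let $\chi$ be a cutoff equal to $1$ near $L$, and set $\beta=\omega_0+d(\chi\lambda)$. This form equals $\omega_0$ outside a compact set. If $T$ is a nonzero positive current with $\supp\partial T\subset L$, then
\[
T(\beta)=T(\omega_0)+\partial T(\lambda)\geq T(\omega_1)>0.
\]
Lemma \ref{lem:duality} provides a form $\nu$, and $\mu=\chi\lambda+\nu$ satisfies (\emph{ii}).

Conversely, assume (\emph{ii}), and let $T$ be closed at infinity. Apply (\emph{ii}) to a compact set $L$ containing $\supp\partial T$. The form $\omega_0+d\mu$ is positive, and equals $\omega_1$ on $L$. Therefore
\[
T(\omega_0)+\partial T(\lambda)=T(\omega_0+d\mu)\geq\int_{S_L}\widehat\omega_1\,dm,
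\]
and \eqref{eq:area} follows as $L$ increases to $M$.
\end{proof}

\begin{rem}
\label{rem:average}
Suppose that a compact Lie group preserves $J$, $\omega_0$, $\lambda$ and $L$. Then the average of $\mu$ over this group still satisfies (\emph{ii}).
\end{rem}

\section{Proof of Theorem \ref{thm:mainthm}}
\label{section:proof_mainthm}

We call \emph{triple} a datum $(\alpha,\beta,\lambda)$, where $\alpha,\beta$ are symplectic forms taming $J$ and $\beta-\alpha=d\lambda$. A triple is \emph{decreasing} if $T(\beta)\leq T(\alpha)+\partial T(\lambda)$ for all positive currents $T$ closed at infinity, and \emph{balanced} if equality always holds. Thus $(\alpha,\beta,\lambda)$ is balanced if and only if both $(\alpha,\beta,\lambda)$ and $(\beta,\alpha,-\lambda)$ are decreasing.

\begin{lem}
\label{lem:step}
Let $(\alpha,\beta,\lambda)$ be a decreasing triple, and let $L\subset L'$ be compact sets such that $\lambda=0$ near $L$. There are a decreasing triple $(\alpha',\beta,\lambda')$ and a diffeomorphism $\varphi$ of $M$ such that:
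\begin{enumerate}
\item[a)] $\lambda'=0$ near $L'$, and $\alpha'=\alpha$ near $L$;
\item[b)] $\varphi^*\alpha'=\alpha$, and $\varphi$ is the end of an isotopy which starts at $\id$ and has compact support in $M\setminus L$;
\item[c)] if the first triple is balanced, so is the second one.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{thm:interpolation}, there is a compactly supported form $\mu$, equal to $\lambda$ near $L'$, such that $\alpha'=\alpha+d\mu$ tames $J$. In particular, $\mu=0$ near $L$. Set $\lambda'=\lambda-\mu$. This gives a), and Lemma \ref{lem:moser} gives b). Since $T(d\mu)=\partial T(\mu)$, we have
\[
T(\alpha')+\partial T(\lambda')=T(\alpha)+\partial T(\lambda)
\]
for every $T$. So the new triple is decreasing, and c) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainthm}]
Fix an increasing sequence $(C_k)_{k\geq1}$ of compact sets whose interiors cover $M$. Set
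\[
(\alpha_0,\beta_0,\lambda_0)=(\omega_0,\omega_1,\lambda),\qquad f_0=g_0=\id,\qquad L_0=\emptyset.
\]

(1) Let $L_k=C_k$. Applying Lemma \ref{lem:step} successively to the pairs $L_{k-1}\subset L_k$, we obtain decreasing triples $(\alpha_k,\omega_1,\lambda_k)$, with $\lambda_k=0$ near $L_k$, and diffeomorphisms $\varphi_k$. The maps $f_k=\varphi_k\circ f_{k-1}$ satisfy $f_k^*\alpha_k=\omega_0$. Near $L_k$, we have $\alpha_k=\omega_1$, and $f_j^{-1}=f_k^{-1}$ for all $j\geq k$. Hence the maps $f_k^{-1}$ converge to an injective smooth map $e:M\to M$ with $e^*\omega_0=\omega_1$. This is the required embedding.

\medskip

(2) To obtain a surjective map, we modify the two forms in turn. We construct balanced triples $(\alpha_k,\beta_k,\lambda_k)$, compact sets $L_k$ and diffeomorphisms $f_k,g_k$ such that
\[
\lambda_k=0\text{ near }L_k,\qquad f_k^*\alpha_k=\omega_0,\qquad g_k^*\beta_k=\omega_1 .
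\]
Given these objects at rank $k-1$, set
\[
L_k=L_{k-1}\cup C_k\cup f_{k-1}(C_k)\cup g_{k-1}(C_k).
\]
If $k$ is odd, apply Lemma \ref{lem:step} to $(\alpha_{k-1},\beta_{k-1},\lambda_{k-1})$ and $L_{k-1}\subset L_k$. This defines $\alpha_k$, $\lambda_k$ and $\var$-free notation $\varphi_k$, and we put $\beta_k=\beta_{k-1}$, $f_k=\varphi_k\circ f_{k-1}$, $g_k=g_{k-1}$. If $k$ is even, apply the lemma to $(\beta_{k-1},\alpha_{k-1},-\lambda_{k-1})$ instead. This defines $\beta_k$, $-\lambda_k$ and $\varphi_k$, and we put $\alpha_k=\alpha_{k-1}$, $g_k=\varphi_k\circ g_{k-1}$, $f_k=f_{k-1}$.

For $j>k$, the map $\varphi_j$ is the identity near $L_k$, and $\alpha_j=\beta_j=\alpha_k$ there. It follows that the sequences $(\alpha_j)$ and $(\beta_j)$ are eventually constant on each compact set, with a common limit $\omega_\infty$. It also follows that $f_j^{-1}=f_k^{-1}$ on $L_k$ for $j\geq k$.

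Now let $k$ be even. Then $f_k(C_k)=f_{k-1}(C_k)\subset L_k$, so that $f_j=f_k$ on $C_k$ for all $j\geq k$. Both sequences $(f_j)$ and $(f_j^{-1})$ are therefore eventually constant on each compact set. Their limits are smooth and inverse to each other. Thus $f=\lim f_j$ is a diffeomorphism, and $f^*\omega_\infty=\omega_0$.

Moreover, $f$ is isotopic to the identity. Indeed, run the isotopy leading from $f_{j-1}$ to $f_j$ during the time interval $[1-2^{1-j},1-2^{-j}]$, with a parametrization which is stationary near the endpoints. On each compact set, the resulting path is constant near time $1$.

The same argument, with $k$ odd, shows that $g=\lim g_j$ is a diffeomorphism isotopic to the identity, with $g^*\omega_\infty=\omega_1$. Then $F=g^{-1}\circ f$ satisfies $F^*\omega_1=\omega_0$.

\medskip

In the equivariant case, choose the sets $C_k$ invariant. By Remark \ref{rem:average} and Lemma \ref{lem:moser}, all the objects above can then be taken invariant or equivariant.
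\end{proof}

\section{Proof of the projective case}
\label{section:projective}

\subsection{Proof of Theorem \ref{thm:potentials}}

We first check the inequality \eqref{eq:area} under a one-sided assumption.

\begin{lem}
\label{lem:growth}
Let $\omega_0$ and $\omega_1=\omega_0+dd^cu$ be symplectic forms taming $J$, and let $\rho$ be an exhaustion with $dd^c\rho\leq\omega_0$. If $\limsup u/\rho\leq0$ at infinity, then every positive current $T$ closed at infinity satisfies
\[
T(\omega_1)\leq T(\omega_0)+\partial T(d^cu).
\]
\end{lem}

\begin{proof}
Choose a smooth convex function $h$ with $h(t)=0$ for $t\leq-1$ and $h(t)=t$ for $t\geq1$. Then $0\leq h'\leq1$. For $0<\varepsilon<1$ and $A\in\R$, set
\[
w=(1-\varepsilon)u-\varepsilon\rho+A.
\]
This function tends to $-\infty$ at infinity, so $h(w)$ has compact support. Moreover,
\[
\omega_0+dd^cw=(1-\varepsilon)\omega_1+\varepsilon(\omega_0-dd^c\rho)\geq(1-\varepsilon)\omega_1 .
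\]
By \eqref{eq:square} and \eqref{eq:chain}, we deduce
\[
\omega_0+dd^ch(w)\geq(1-h'(w))\,\omega_0+h'(w)(\omega_0+dd^cw)\geq(1-\varepsilon)h'(w)\,\omega_1 .
\]
For large $A$, we have $h(w)=w$ near $\supp\partial T$. Applying $T$ to the last inequality then gives
\[
T(\omega_0)+(1-\varepsilon)\,\partial T(d^cu)-\varepsilon\,\partial T(d^c\rho)\geq(1-\varepsilon)\,T\bigl(h'(w)\,\omega_1\bigr).
\]
As $A\to+\infty$, the function $h'(w)$ increases to $1$, and the right-hand side tends to $(1-\varepsilon)T(\omega_1)$. It remains to let $\varepsilon$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potentials}]
Dividing $\rho$ by $C$, we may assume that $dd^c\rho\leq\omega_0$. By Lemma \ref{lem:growth}, the triple $(\omega_0,\omega_1,d^cu)$ is decreasing. The function $\rho'=\rho+u$ is an exhaustion, with $dd^c\rho'\leq\omega_1$ and $u=o(\rho')$. So the triple $(\omega_1,\omega_0,-d^cu)$ is decreasing too, and Theorem \ref{thm:mainthm} applies.
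\end{proof}

\begin{rem}
The hypothesis $u=o(\rho)$ cannot be weakened to $|u|\leq\varepsilon\rho$. For $\rho=\log(1+|z|^2)$ on $\C^n$, the forms $dd^c\rho$ and $(1+\varepsilon)dd^c\rho$ have different volumes.
\end{rem}

\subsection{Proof of Corollary \ref{cor:projective}}

Let $Z=X\setminus U$. If $Z$ is empty, the statement is Moser's theorem. Otherwise, let $P_1,\ldots,P_s$ be homogeneous polynomials of the same degree $e$ whose common zero set is $Z$, and define on $U$ the function
\[
\rho=-\log\frac{|P_1|^2+\cdots+|P_s|^2}{|z|^{2e}}.
\]
Since $\log\sum|P_i|^2$ is plurisubharmonic, we have $dd^c\rho\leq e\,\FS$. Since the $P_i$ vanish on $Z$, we have $\rho\geq-2\log\dist(\cdot,Z)-C$ for some constant $C$. Hence $\rho$ is an exhaustion of $U$ and $u=o(\rho)$. Theorem \ref{thm:potentials} gives the first assertion.

For the three examples, note that the hypothesis on $u$ holds in the following situation. There is a compactification $\overline U\to X$ of $U$ whose boundary has local equations $z_1\cdots z_l=0$, and near this boundary
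\begin{equation}
\label{eq:loglog}
u=O\bigl(\log\bigl|\log|z_1\cdots z_l|\bigr|\bigr).
\end{equation}
Indeed, the map $\overline U\to X$ is Lipschitz and sends the boundary into $Z$, so that $\dist(\cdot,Z)\leq C|z_1\cdots z_l|^{1/l}$.

\medskip

a) For a suitable $k$, the Baily--Borel compactification is embedded in $\C P^N$ by modular forms $f_0,\ldots,f_N$, which are sections of $K_U^{\otimes k}$ \cite{baily_borel}. If $\|\cdot\|$ is the Petersson norm, the Bergman form equals $\frac1k\FS+dd^cu$, with $u=-\frac1k\log\sum\|f_i\|^2$. Let $\overline U$ be a smooth toroidal compactification, with boundary $D$. Mumford \cite[Theorem 3.1 and Proposition 3.4]{mumford} proved that the $f_i$ generate the bundle $(K_{\overline U}+D)^{\otimes k}$, and that the Petersson norm of a local generator and its inverse are bounded by a power of $|\log|z_1\cdots z_l||$. This is \eqref{eq:loglog}.

b) Embed $X$ by a multiple of $K_X+D$, and let $s_i$ be sections defining the components of $D$, equipped with smooth norms $|s_i|<1$. By \cite{kobayashi}, the complete K\"ahler--Einstein form, suitably normalized, equals $c\,\FS+dd^cu$ with $u=-\sum_i\log(\log|s_i|^2)^2+O(1)$. So \eqref{eq:loglog} holds again.

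c) Embed $X$ by a multiple of the polarization. By \cite[Section 7]{egz}, the singular K\"ahler--Einstein form is a smooth K\"ahler form on the smooth locus, equal to $c\,\FS+dd^cu$ with $u$ bounded. \qed

\section{Proof of the Stein and Hadamard cases}
\label{section:stein}

\subsection{Maximal forms}

\begin{defn}
A symplectic form $\omega$ taming $J$ is \emph{maximal} if the triple $(\omega,\omega+d\lambda,\lambda)$ is decreasing for every $1$-form $\lambda$ such that $\omega+d\lambda>0$.
\end{defn}

By Theorem \ref{thm:mainthm}, \emph{two cohomologous maximal forms are symplectomorphic}. The next statement gives two criteria for maximality.

\begin{thm}
\label{thm:maximal}
Let $b\leq+\infty$, and let $\sigma:M\to\,]-\infty,b[$ be a smooth plurisubharmonic function such that $\{\sigma\leq c\}$ is compact for all $c<b$. A symplectic form $\omega$ taming $J$ is maximal in each of the following cases:
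\begin{enumerate}
\item[a)] $b=+\infty$, and $\omega\geq a(\sigma)\,d\sigma\wedge d^c\sigma$ outside a compact set, where $a\geq0$ is continuous and $\int^{+\infty}a(t)\,dt=+\infty$;
\item[b)] $\sigma=o(\rho)$ for some exhaustion $\rho$ such that $dd^c\rho\leq\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T$ be a positive current closed at infinity, defined by a measure $m$. If $T(\omega)=+\infty$, there is nothing to prove, so we assume that $T(\omega)$ is finite. Choose $c<b$ such that $\sigma<c$ on $\supp\partial T$. Define a positive Radon measure $\tau$ on $]c,b[$ by
\[
\int\kappa\,d\tau=T\bigl(\kappa(\sigma)\,d\sigma\wedge d^c\sigma\bigr).
\]
We first show that $\tau=0$.

In case a), let $\kappa\geq0$ be smooth with compact support in $]c,b[$. Then $T$ vanishes on $d(\kappa(\sigma)d^c\sigma)$, that is,
\[
\int\kappa'\,d\tau=-T\bigl(\kappa(\sigma)\,dd^c\sigma\bigr)\leq0 .
\]
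So the distributional derivative of $\tau$ is nonnegative, and $\tau=\Theta(t)\,dt$ for a nondecreasing function $\Theta\geq0$. If $\Theta$ were not identically zero, we would get $T(\omega)\geq\int_{t_0}^{+\infty}a\,\Theta\,dt=+\infty$ for large $t_0$.

In case b), choose a smooth function $h$ which vanishes on $]-\infty,c]$, with $h''>0$ on $]c,+\infty[$ and $h'$ bounded. The function $u=h(\sigma)$ is plurisubharmonic, is $o(\rho)$, and vanishes near $\supp\partial T$. Lemma \ref{lem:growth} gives $T(\omega)+T(dd^cu)\leq T(\omega)$, so $T(dd^cu)=0$. By \eqref{eq:chain}, we obtain $\int h''\,d\tau=0$, hence $\tau=0$.

By \eqref{eq:square}, the vanishing of $\tau$ means that $d\sigma(v)=d\sigma(Jv)=0$ for $m$-almost every $v$ above $\{\sigma>c\}$. Let $\chi$ be a cutoff which is a function of $\sigma$ and equals $1$ near $\{\sigma\leq c\}$. For any $1$-form $\lambda$, we then have $T(d\chi\wedge\lambda)=0$, and consequently
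\[
T\bigl(\chi\,(\omega+d\lambda)\bigr)=T(\chi\omega)+T(d(\chi\lambda))=T(\chi\omega)+\partial T(\lambda).
\]
If $\omega+d\lambda>0$, we let $\chi$ increase to $1$ and find $T(\omega+d\lambda)=T(\omega)+\partial T(\lambda)$.
\end{proof}

For any strictly plurisubharmonic exhaustion $\psi$, criterion b) with $\sigma=\psi$ and $\rho=e^\psi$ shows that $\Omega_\psi$ is maximal. Therefore \emph{every exact maximal form is symplectomorphic to $\Omega_\psi$}.

\subsection{Proof of Corollary \ref{cor:stein}}

In each case we apply criterion b) of Theorem \ref{thm:maximal}. In case a), take $\sigma=\log(1+|z|^2)$ and $\rho=\phi$. In the other two cases, take the bounded function $\sigma$ given by hyperconvexity; it is $o(\rho)$ for every exhaustion $\rho$. In case b), take $\rho=\phi$. In case c), recall that a complete manifold of bounded curvature has an exhaustion with bounded Hessian \cite[Section 3]{shi}. As the metric is K\"ahler, a small multiple $\rho$ of this function satisfies $dd^c\rho\leq\omega$.

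Now let $M$ be a bounded hyperconvex domain. (For such domains, our definition agrees with the usual one, in which $\sigma$ is only continuous \cite{kerzman_rosay}.) The Bergman form has as a potential the logarithm of the Bergman kernel, which is an exhaustion by \cite{ohsawa}. The complete K\"ahler--Einstein form has as a potential a positive multiple of the logarithm of its volume density, which is an exhaustion by \cite{mok_yau}. So both forms fall under case b).

A bounded convex domain is hyperconvex, and has an exhaustion $\psi$ with positive definite Hessian. Teichm\"uller space is a bounded hyperconvex domain \cite{krushkal}. On it, the sum $\psi$ of the geodesic length functions of a filling system of curves is a strictly plurisubharmonic exhaustion with a single critical point, which is nondegenerate \cite{wolpert}. In both cases $M$ is contractible, so all K\"ahler forms are exact, and Lemma \ref{lem:standard} identifies $(M,\Omega_\psi)$ with $\R^{2n}$. \qed

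\subsection{Proof of Corollary \ref{cor:hadamard}}

On an almost K\"ahler manifold, every function $f$ satisfies
\[
dd^cf(v,Jv)=\Hess f(v,v)+\Hess f(Jv,Jv).
\]
This identity is the key step of \cite{cg}, where it is traced back to Harvey and Lawson. By the Hessian comparison theorem, the exhaustion $\psi=r^2$ thus satisfies $dd^c\psi\geq4\omega$. It has a single critical point, which is nondegenerate, and $d\psi\wedge d^c\psi\leq4r^2\omega$. For $\sigma=\log(1+\psi)$, we deduce
\[
dd^c\sigma\geq\frac{4(1+r^2)-4r^2}{(1+r^2)^2}\,\omega\geq0
\quad\text{and}\quad
d\sigma\wedge d^c\sigma\leq\frac{4}{1+r^2}\,\omega .
\]
The hypothesis now gives $\omega'\geq c'\sigma^{-1}d\sigma\wedge d^c\sigma$ outside a compact set, for some $c'>0$. So $\omega'$ is maximal, by criterion a). It is exact since $M$ is contractible. Hence it is symplectomorphic to $\Omega_\psi$, and we conclude by Lemma \ref{lem:standard}. \qed

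\begin{rem}
By the Schwarz lemma of Yau and Royden \cite{royden}, a complete K\"ahler metric on $G/K$ with Ricci curvature bounded below dominates a positive multiple of the invariant metric. Corollary \ref{cor:hadamard} shows that every such metric is symplectomorphic to $\R^{2n}$, whatever the sign of its curvature.
\end{rem}

\subsection{Curves do not suffice}

We end with a K\"ahler form whose failure to be maximal is not detected by any curve.

\begin{exmp}
\label{exmp:irrational}
Let $M=(\C^*)^2$, with coordinates $z_j=e^{x_j+i\theta_j}$. Fix an irrational number $s$, set $y=x_2-sx_1$, and consider
\[
\omega_0=dd^c(e^{-x_1}+y^2),\qquad\omega_1=dd^c(x_1^2+x_2^2).
\]
For a function $\phi$ of $(x_1,x_2)$, we have $dd^c\phi=\sum dp_j\wedge d\theta_j$ with $p_j=\partial\phi/\partial x_j$. So $(M,\omega_1)$ is $T^*T^2$, whereas $(M,\omega_0)$ is its open subset $\{p_1+sp_2<0\}$. By the theorem of Benci and Sikorav \cite{sikorav}, symplectomorphic domains $T^2\times A$ and $T^2\times A'$, with $A,A'$ convex, have affinely isomorphic bases. Hence $\omega_0$ and $\omega_1$ are not symplectomorphic.

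However, let $C$ be an unbounded closed complex curve in the complement of a compact set. We claim that it has infinite area for both forms. For the flat form $\omega_1$, this follows from Lelong's monotonicity formula. Suppose that its $\omega_0$-area is finite. On each set $\{x_1\leq t\}$, the form $\omega_0$ dominates a positive multiple of $\omega_1$, so the part of $C$ in this set is bounded. For large regular values $t$, the slices $\gamma_t=C\cap\{x_1=t\}$ are therefore nonempty homologous compact cycles. Let $2\pi k_j$ be the integral of $d\theta_j$ over $\gamma_t$. Then $k_1,k_2$ are integers, and $k_1>0$.

On $C$, write $d\log z_2-s\,d\log z_1=f\,d\log z_1$. Then $\int_{\gamma_t}|f|\,d\theta_1\geq2\pi|k_2-sk_1|$. As $\omega_0\geq2\,dy\wedge d^cy$, the Cauchy--Schwarz inequality bounds the area of $C$ below by
\[
2\int^{+\infty}dt\int_{\gamma_t}|f|^2\,d\theta_1\geq4\pi\int^{+\infty}\frac{(k_2-sk_1)^2}{k_1}\,dt=+\infty,
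\]
a contradiction. The obstruction is carried instead by the hypersurface $\{y=0,\ x_1\geq0\}$. Averaging its complex leaves gives a positive current closed at infinity, whose area is finite for $\omega_0$ and infinite for $\omega_1$.
\end{exmp}

We do not know whether every K\"ahler form of bounded geometry on a Stein manifold is maximal. Corollary \ref{cor:stein} settles the hyperconvex case.

\begin{thebibliography}{99}

\bibitem{baily_borel} W.~Baily and A.~Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{84} (1966).

\bibitem{cieliebak_eliashberg} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications \textbf{59}, 2012.

\bibitem{cg} D.~Cristofaro-Gardiner, \emph{The symplectic Hadamard question}, arXiv:2607.12940.

\bibitem{cpt} S.~Curry, \'A.~Pelayo and X.~Tang, \emph{Symplectic stability on manifolds with cylindrical ends}, J. Geom. Anal. \textbf{29} (2019).

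\bibitem{deltour} G.~Deltour, \emph{On a generalization of a theorem of McDuff}, arXiv:1102.4723.

\bibitem{eliashberg_gromov} Y.~Eliashberg and M.~Gromov, \emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. \textbf{52}, Part 2, AMS, 1991.

\bibitem{egz} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{greene_shiohama} R.~Greene and K.~Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{255} (1979).

\bibitem{harvey_lawson} R.~Harvey and H.~B.~Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. \textbf{74} (1983).

\bibitem{kerzman_rosay} N.~Kerzman and J.-P.~Rosay, \emph{Fonctions plurisousharmoniques d'exhaustion born\'ees et domaines taut}, Math. Ann. \textbf{257} (1981).

\bibitem{kobayashi} R.~Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. \textbf{21} (1984).

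\bibitem{krushkal} S.~Krushkal, \emph{Strengthening pseudoconvexity of finite-dimensional Teichm\"uller spaces}, Math. Ann. \textbf{290} (1991).

\bibitem{loi_mossa} A.~Loi and R.~Mossa, \emph{Some remarks on homogeneous K\"ahler manifolds}, Geom. Dedicata \textbf{179} (2015).

\bibitem{mnw} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013).

\bibitem{mcduff} D.~McDuff, \emph{The symplectic structure of K\"ahler manifolds of nonpositive curvature}, J. Differential Geom. \textbf{28} (1988).

\bibitem{mclean} M.~McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. \textbf{191} (2020).

\bibitem{mok_yau} N.~Mok and S.-T.~Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. \textbf{39}, Part 1, AMS, 1983.

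\bibitem{moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

\bibitem{mumford} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem{ohsawa} T.~Ohsawa, \emph{On the Bergman kernel of hyperconvex domains}, Nagoya Math. J. \textbf{129} (1993).

\bibitem{royden} H.~L.~Royden, \emph{The Ahlfors--Schwarz lemma in several complex variables}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem{shi} W.-X.~Shi, \emph{Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. \textbf{45} (1997).

\bibitem{sikorav} J.-C.~Sikorav, \emph{Rigidit\'e symplectique dans le cotangent de $T^n$}, Duke Math. J. \textbf{59} (1989).

\bibitem{sullivan} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976).

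\bibitem{witt_nystrom} D.~Witt Nystr\"om, \emph{Canonical growth conditions associated to ample line bundles}, Duke Math. J. \textbf{167} (2018).

\bibitem{wolpert} S.~Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. \textbf{25} (1987).

\end{thebibliography}

\end{document}
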